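\documentclass[10pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,esint,hyperref}
\theoremstyle{remark}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{scheme}[theorem]{Scheme}
\newtheorem{Remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cof}{cof}

\title[Second-order Ball--Evans approximation]{Diffeomorphic and finite element approximation of planar homeomorphisms in second-order Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hencl~\cite{Hencl} asks whether a homeomorphism of class $W^{2,q}$ can be approximated by diffeomorphisms in the $W^{2,q}$ norm, and records that this second-order Ball--Evans problem is open already in the plane. We solve the planar problem for every $1\le q<\infty$, with no assumption on the domain, the Jacobian or the inverse map. The approximations have the same image and boundary data as the given map, and may be chosen smooth or $C^1$ and piecewise quadratic. They are obtained by radial truncation, mollification and interpolation, as are the recovery sequences of Elafandi and Weber~\cite{EW}. To control the truncation, we prove an extension theorem for Jordan curves whose second-order bound does not depend on the shape of the enclosed region.
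\end{abstract}
\maketitle

\section{Introduction}
The deformation of an elastic body is a one-to-one map, since matter cannot interpenetrate. Variational methods produce such maps in Sobolev spaces, whereas calculations and finite element methods deal with smooth or piecewise polynomial maps. It is therefore important to know whether a Sobolev homeomorphism is a limit of regular homeomorphisms. Neither mollification nor interpolation preserves injectivity, and the question is known as the Ball--Evans problem~\cite{Ball}.

\subsection{Approximation of deformations with two derivatives}
In models of second-grade materials, which go back to Toupin~\cite{Toupin}, a deformation $f$ has an energy such as
\[
\int_\Omega \big(W(\nabla f)+\delta_0|\nabla^2f|^q\big)\,dx,\qquad 1\le q<\infty .
\]
The corresponding approximation problem in $W^{2,q}$ is Open Problem~6 in Hencl's survey~\cite{Hencl}, where even its planar case is expected to be much harder than the first-order problem. We settle that case. Theorem~\ref{thm:main} states that for every homeomorphism $f\in W^{2,q}_{\rm loc}$ between open subsets $\Omega,\Omega'$ of the plane, there are smooth diffeomorphisms $f_k:\Omega\to\Omega'$ with
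\[
f_k-f\in W^{2,q}_0(\Omega),\qquad \|f_k-f\|_{W^{2,q}}+\|f_k-f\|_{L^\infty}\to0 .
\]

Part of our construction resembles one of Elafandi and Weber~\cite{EW}. To approximate tensor fields in a quartic Landau--de Gennes energy, they truncate the values radially, then mollify, and then interpolate. The truncation need not decrease the energy. It is enough that its error has an integrable majorant, and they add a term to the energy which supplies one.

We use three similar steps, but truncate near a critical value $y$ of $f$ instead of near infinity. Collapsing a small disc around $y$ hides the singularity, so that any diffeomorphism can be put in its place at no cost. The second derivative of the truncated map contains an error of size
\begin{equation}\label{eq:error}
\frac{|\nabla f|^2}{|f-y|}.
\end{equation}
We cannot add this quantity to the norm, and $f$ may have uncountably many critical values. Most of the work thus goes into replacing $f$ by a nearby map which has a discrete set of such values, and for which~\eqref{eq:error} is bounded. The main tool is Theorem~\ref{thm:ext}, which fills in a Jordan curve with control of two derivatives, however thin or winding its interior may be.

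\subsection{Related work}
The planar problem in $W^{1,p}$ was solved by Iwaniec, Kovalev and Onninen~\cite{IKO} for $p>1$ and by Hencl and Pratelli~\cite{HP} for $p=1$. Daneri and Pratelli~\cite{DP} treated bi-Lipschitz maps, and a solution of the first-order problem in three dimensions has been announced in~\cite{OAI}. For second derivatives, the closest work is that of Campbell and Hencl~\cite{CH}, who approximate planar $W^{2,1}$ homeomorphisms outside a set of small measure. The recent preprint of D'Onofrio~\cite{DO} is also devoted to $q=1$; we do not use it, and claim no priority over it for that exponent. We know of no earlier solution for any $q>1$.

The plan of modifying a map on a grid and then filling in the cells comes from~\cite{DP,HP}. Flattening along a randomly placed grid is a form of the opening technique of~\cite{BL,BPV}. Sums of square roots govern $C^2$ reparametrization in~\cite{LP}, and $C^1$ approximation outside a set of small Hausdorff content appears in~\cite{BKK}. We also borrow trapezoidal decompositions and polygon triangulations from computational geometry~\cite{deBerg}, and a counting argument of the type used in~\cite{CN}.

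\subsection{Outline of this paper}
Section~\ref{sec:pre} collects definitions. Section~\ref{sec:trunc} carries out the truncation and mollification for maps for which~\eqref{eq:error} is bounded. In Section~\ref{sec:ext}, we construct such maps from their boundary values. Section~\ref{sec:main} proves the approximation theorem. Two calculus lemmas are deferred to the appendix.

\section{Preliminaries}\label{sec:pre}
Fix $1\le q<\infty$ and domains $\Omega,\Omega'\subset\R^2$. We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $q$, and $A\approx B$ if also $B\lesssim A$. Constants denoted by $C_*$ may depend on the map under consideration. The unit disc is $\DD$. We use the function
\begin{equation}\label{eq:S}
S(t)=3t^2-2t^3,\qquad\text{which satisfies}\qquad (S')^2\le36\,S(1-S)\quad\text{on }[0,1].
\end{equation}

A \emph{gauge} is a positive $\frac1{100}$-Lipschitz function $r$ on $\Omega$ with $100r\le\min\{1,\dist(\cdot,\partial\Omega)\}$. Every positive continuous function dominates a gauge. Put
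\[
\|u\|_r=\sum_{k=0}^2\|r^{k-2}\nabla^ku\|_{L^q(\Omega)} .
\]
If this is finite, then cutting off shows that $u\in W_0^{2,q}(\Omega)$, and $\|u\|_{W^{2,q}}+\|u\|_{L^\infty}\lesssim\|u\|_r$. A Whitney decomposition gives, for each gauge, a locally finite triangulation of $\Omega$ with angles $\gtrsim1$ and $r\lesssim\diam T\le r/100$ on each triangle $T$.

We will use the following consequence of degree theory. Let $v:U\to O$ be a proper map between open sets, of degree one over each component of $O$. If $\tilde v\in C^1(U)$ and
\begin{equation}\label{eq:deg}
\det\nabla\tilde v>0,\qquad |\tilde v-v|\le\tfrac12\min\{1,\dist(v,\partial O)\},
\end{equation}
then $\tilde v$ is a diffeomorphism of $U$ onto $O$. Indeed, the linear homotopy is proper, so $\tilde v$ is a covering with one sheet.

A proper surjection $v:\Omega\to\Omega'$ of class $C^1\cap W^{2,q}_{\rm loc}$ is \emph{tame} if $\det\nabla v\ge0$ and there is a locally finite set $Y\subset\Omega'$ such that:
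\begin{itemize}
\item[(T1)] for $y\notin Y$, the fiber $v^{-1}(y)$ is a point or an arc, and $\nabla v\ne0$ on it;
\item[(T2)] for $y\in Y$, we have $|\nabla v|^2\le C_*|v-y|$ near $v^{-1}(y)$.
\end{itemize}
We use the same term for maps onto a closed Jordan domain.

A \emph{piece} is a curve $a\in W^{2,q}((0,1);\R^2)$ with $a'\neq0$ on $[0,1]$ and $\int_0^1|a''|/|a'|\le1$. Its speed varies by at most a factor $e$, and its tangent turns by at most one radian in total. Its \emph{cost} is
\[
\tau(a)=\big(\|a'\|_{L^\infty}+\|a''\|_{L^q}\big)^{1/2}.
\]
This is roughly the time needed to traverse the piece from rest to rest with unit acceleration. A \emph{chain} is a simple arc or Jordan curve made of finitely many pieces and having no cusps: at each junction, or \emph{node}, the two outgoing tangent rays are distinct. The cost of a chain is the sum of the costs of its pieces.

\section{Truncation and mollification of tame maps}\label{sec:trunc}
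We first deal with the points where the gradient has rank one.

\begin{lemma}\label{lem:rank}
Let $v:\Omega\to\Omega'$ be a continuous proper surjection in $W^{2,q}_{\rm loc}$, let $O\subset\Omega'$ be open, and let $U=v^{-1}(O)$. Suppose that $v\in C^1(U)$, that $\nabla v\ne0$ and $\det\nabla v\ge0$ in $U$, and that the fibers over $O$ are points or arcs. Then there is a continuous map $\tilde v$ which equals $v$ outside $U$, satisfies~\eqref{eq:deg} in $U$, and is a smooth diffeomorphism of $U$ onto $O$. The difference $\tilde v-v$ can be made arbitrarily small in $\|\cdot\|_r$ for a given gauge, and in $C^1\cap W^{2,q}$ on each member of a given locally finite family of compact subsets of $U$.
\end{lemma}
\begin{proof}
For each $y\in O$ there is a smooth map $w$ with $\cof\nabla v:\nabla w>0$ on $v^{-1}(y)$. If the fiber is a point, a linear map will do. Otherwise the fiber lies locally in a regular level curve of a component of $v$, and so is a $C^1$ arc. Along it, $\cof\nabla v=b\otimes\theta$, where $\theta$ is the unit tangent and $b\ne0$ is continuous. We integrate $b$ along the arc, extend the result to a $C^1$ map, and mollify.

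By properness, we obtain a locally finite partition of unity $\chi_k\in C_c^\infty(O)$ and smooth maps $w_k$ with $\cof\nabla v:\nabla w_k\ge1$ on $v^{-1}(\operatorname{supp}\chi_k)$. Put $\tilde v=v+\sum\eps_k\chi_k(v)w_k$. Then
\[
\nabla\tilde v=(I+P)\nabla v+R,\qquad P=\sum\eps_kw_k\otimes\nabla\chi_k(v),\qquad R=\sum\eps_k\chi_k(v)\nabla w_k .
\]
If each $\eps_k>0$ is small enough, then in $U$
\[
\det\nabla\tilde v=\det(I+P)\det\nabla v+\cof(I+P)\cof\nabla v:R+\det R\ \ge\ \tfrac12\sum\eps_k\chi_k(v)>0 .
\]
The degree of $v$ over $O$ is one, since the fiber over a regular value is a single point with positive Jacobian. Finally we mollify $\tilde v$ in $U$ with a partition of unity. The total change is a sum of compactly supported terms, each as small as we like in $C^1\cap W^{2,q}$. This gives~\eqref{eq:deg} and the remaining assertions.
\end{proof}

\begin{lemma}\label{lem:trunc}
If $v:\Omega\to\Omega'$ is tame, $r$ is a gauge and $\eps>0$, then there is a smooth diffeomorphism $g:\Omega\to\Omega'$ with $\|g-v\|_r<\eps$.
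\end{lemma}
\begin{proof}
Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. On a locally finite family of disjoint discs $B(y,2\rho_y)\Subset\Omega'$, $y\in Y$, define the truncation
\[
\Phi(y+u)=y+\chi(|u|/\rho_y)\,u,
\]
and let $\Phi$ be the identity elsewhere. For small $\rho_y$, condition (T2) gives on $v^{-1}(B(y,2\rho_y))$ the bound
\[
|\nabla^2(\Phi\circ v)|\lesssim|\nabla^2v|+|\nabla v|^2/\rho_y\lesssim|\nabla^2v|+C_* .
\]
The derivatives of $v$ and $\Phi\circ v$ vanish almost everywhere on $v^{-1}(y)$. By dominated convergence, we can choose the radii so that $\|\Phi\circ v-v\|_r<\eps/3$.

Apply Lemma~\ref{lem:rank} with $O=\Omega'\setminus Y$. Both $\Phi\circ v$ and $\Phi\circ\tilde v$ are constant near each fiber over $Y$, so we can arrange that $\|\Phi\circ\tilde v-\Phi\circ v\|_r<\eps/3$. The set $\tilde v^{-1}(\overline B(y,\rho_y/2))$ is compact and is bounded by one smooth Jordan curve. It is therefore a closed disc. Replace $\tilde v$ there by any diffeomorphism onto $\overline B(y,\rho_y/2)$ which agrees with $\tilde v$ near the boundary. We obtain a diffeomorphism $\hat v:\Omega\to\Omega'$ with $\Phi\circ\hat v=\Phi\circ\tilde v$. Replacing $\chi$ by $\delta_y+(1-\delta_y)\chi$ turns $\Phi$ into a diffeomorphism $\hat\Phi$, and $g=\hat\Phi\circ\hat v$ works if the $\delta_y>0$ are small enough.
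\end{proof}

\section{Extension of closed chains}\label{sec:ext}
In this section, $a_1,\dots,a_n$ is a positively oriented closed chain bounding a domain $D$, and $\tau_k=\tau(a_k)$. Until Theorem~\ref{thm:ext}, we scale the chain so that $\sum\tau_k=1$. We will sweep out $D$ by a sequence of elementary moves, for which we need a decomposition.

A \emph{bead} is a subarc of a piece which is a graph of slope at most $1$ over one of the coordinate axes. (Bounds on slopes refer to their absolute values.) A \emph{tent} over such a subarc is a polygonal graph over the same interval, with the same endpoints, with at most three segments, and with slopes at most $2$, which lies in $D$ apart from its endpoints. A \emph{corridor} is a subset of $\overline D$ which, after a translation and possibly an exchange of the axes, has the form
\begin{equation}\label{eq:corridor}
\{0\le y_1\le w,\ p^-(y_1)\le y_2\le p^+(y_1)\},\qquad 0<p^+-p^-\le4w .
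\end{equation}
Its two \emph{sides}, the graphs of $p^\pm$, are required to be beads, and its two \emph{ends} are crosscuts of $D$.

\begin{lemma}\label{lem:decomp}
After a rotation, $D$ can be divided into finitely many corridors, regions under tents, and simple polygons whose edges are segments of tents or ends of corridors. The sides of the corridors and the arcs under the individual segments of the tents divide $\partial D$ into beads whose lengths $\ell_i$ satisfy $\sum\sqrt{\ell_i}\lesssim1$.
\end{lemma}
\begin{proof}
Let $N_k$ count the points of $a_k$ at which the direction of the tangent is a multiple of $\pi/4$. Its average over all rotations is $\lesssim1$, so for some rotation $\sum(N_k+1)\tau_k\lesssim1$. Cut the pieces at these points, making sure that there are at least three arcs. We call these arcs \emph{curved}, to distinguish them from the segments added below. Each is a graph over either axis. It is \emph{flat} or \emph{steep} according as its slope is less or greater than $1$ in its interior.

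Consider more generally a Jordan domain $G$ without cusps which is bounded by at least three curved arcs or segments. Let $\Lambda(G)$ be the sum of the square roots of their lengths; thus $\Lambda(D)\lesssim1$. We describe a procedure which eliminates the flat curved arcs of $G$.

Cut $G$ along all vertical crosscuts which end at a node. This gives trapezoids $\{a<y_1<b,\ p^-<y_2<p^+\}$, of widths $w=b-a$, each having its bottom and its top in a single arc. No two trapezoids have the same pair of arcs. Otherwise, by simple connectivity, the whole region between them and between the two arcs would lie in $G$, and no node could separate them. Hence the trapezoids are the edges of a simple planar graph whose vertices are the arcs. A trapezoid with $\sqrt w>s$ joins two arcs longer than $s^2$, and by Euler's formula there are at most three times as many such trapezoids as such arcs. Integration in $s$ gives
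\begin{equation}\label{eq:count}
\sum\sqrt w\le3\Lambda(G).
\end{equation}

Call a trapezoid \emph{separable} if there is an affine function $l$ of slope less than $2$ with $p^-<l<p^+$ on $[a,b]$, except possibly at one endpoint where the three graphs meet with distinct tangents. A trapezoid with exactly one flat curved side, say $p^-$, is separable. Indeed, suppose first that the two sides meet, say at $a$. Since $p^+$ is steep or affine and there is no cusp,
\[
\sup_x\frac{p^-(x)-p^-(a)}{x-a}<\inf_x\frac{p^+(x)-p^+(a)}{x-a},
\]
and we take a slope slightly above the supremum. If the sides do not meet and $p^+$ is affine with slope at most $1$, we lower $p^+$ slightly. In the remaining case we may assume that $(p^+)'\ge1$, and we take the line of slope $1$ through the midpoint of the left end.

A trapezoid with two flat curved sides is separable, by a horizontal line, if $p^+-p^->2w$ somewhere. If not, we divide it into a corridor and two very narrow trapezoids at its ends. The latter are separable, since there are no cusps.

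In each separable trapezoid with a flat curved side, perturb $l$ to two distinct separating functions $l^-\le l^+$. If the bottom is flat and curved, give it the tent
\[
\min\{l^-(x),\ p^-(a)+(x-a),\ p^-(b)+(b-x)\},
\]
and treat the top in the same way using $l^+$. Remove the corridors and the regions under the tents. A positive part of the angle at each corner of a separable trapezoid is left, so the remaining Jordan domains have no cusps. We have not subdivided any steep arc or old segment, and each trapezoid contributes boundedly many new segments of length $\lesssim w$. By~\eqref{eq:count}, the sum of $\Lambda$ over the remaining domains is $\lesssim\Lambda(G)$.

Apply this procedure to $D$, and then, with the axes exchanged, to each remaining domain. Only polygons are left. The bound for the beads follows from~\eqref{eq:count}.
\end{proof}

Triangulate the polygons by diagonals, using all their vertices. The triangles and corridors will be called \emph{cells}. Their adjacency graph is a tree, and we choose a triangle as its root.

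Write the bead $i$ as $a_k(J_i)$, and let $m_i^0=\ell_i+|J_i|^2\tau_k^2$. For a corridor $K$, let $m_K$ be the sum of $m_i^0$ over its two sides. We obtain the \emph{weights} $m_i$ from the $m_i^0$ by adding, for each corridor $K$, the amount $m_K$ to its two sides and to the beads adjacent to them. Lemma~\ref{lem:decomp} gives
\begin{equation}\label{eq:weights}
\sum\sqrt{m_i}\approx1 .
\end{equation}
If the bead is the graph of $p_i$ over an interval of length $w_i$, then $w_i\approx|J_i||a_k'|$ and $|p_i''|\lesssim|a_k''|/|a_k'|^2$. Therefore
\begin{equation}\label{eq:curv}
\sum_i\Big(\frac{w_i}{\sqrt{m^0_i}}\Big)^{2q-1}\int|p_i''|^q\lesssim\sum_k\tau_k^{1-2q}\int_0^1|a_k''|^q\le1 .
\end{equation}

\begin{scheme}\label{scheme}
We define a family of closed curves $v^*(\cdot,\lambda)$. Give the beads consecutive parameter intervals $[t_i,t_i+\sqrt{m_i}]$. Let $\xi\in[0,1]$ be the affine coordinate on the interval over which the bead is a graph, and put $\xi=S((t-t_i)/\sqrt{m_i})$. This defines the initial curve $c^*$. We now perform the following moves in succession. A move of weight $\mu$ starting at $\lambda_0$ has duration $\sqrt\mu$, and is linear in $\zeta=S((\lambda-\lambda_0)/\sqrt\mu)$. Beads which are not mentioned stay at rest.
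\begin{enumerate}
\item Each bead under a tent moves onto the tent, perpendicularly to its axis. The weight is $1$.
\item The cells other than the root are removed one at a time, leaves first. When a cell is removed, all of its boundary but one segment lies on the current curve. The beads on that part move to the remaining segment, where they are placed in order, affinely in $\xi$, and with lengths proportional to their weights.
\begin{itemize}
\item For a triangle whose two sides carry total weights $M_1$ and $M_2$, the move has weight $\min\{M_1,M_2\}$.
\item For a corridor $K$ as in~\eqref{eq:corridor}, the move has weight $m_K$, and is linear in the chart
\[
G(X)=\big(X_1,\ p^-(X_1)+X_2\,(p^+-p^-)(X_1)/w\big),\qquad X\in[0,w]^2 .
\]
\end{itemize}
\item The boundary of the root contracts to its barycenter. The weight is $1$.
\end{enumerate}
\end{scheme}

\begin{lemma}\label{lem:scheme}
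Scheme~\ref{scheme} has total duration $\approx1$. It defines a tame map $v^*$ onto $\overline D$ with $\|\nabla^2v^*\|_{L^q}\lesssim1$, and $Y\cap\partial D$ is the set of ends of beads.
\end{lemma}
\begin{proof}
{\bf Duration:} Consider the sum of $\sqrt M$ over the sides of cells which make up the current curve, where $M$ is the total weight on a side. After the first move it equals $\sum\sqrt{m_i}$. It does not increase when a corridor is removed. When a triangle is removed, it decreases by
\[
\sqrt{M_1}+\sqrt{M_2}-\sqrt{M_1+M_2}\ge(2-\sqrt2)\sqrt{\min\{M_1,M_2\}} .
\]
The claim follows from~\eqref{eq:weights}.

\medskip
{\bf Second derivatives:} The parameter cylinder is divided into rectangles, one for each bead and move. Since $S'(0)=S'(1)=0$, the map $v^*$ is $C^1$, and it suffices to estimate it in these rectangles. Suppose that a bead is affine in $\xi$, has length $\lesssim m_i$ before and after a linear move, and is displaced by $\lesssim\mu$. Then
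\begin{equation}\label{eq:bilinear}
|\partial_t^2v^*|+|\partial_\lambda^2v^*|\lesssim1,\qquad|\partial_t\partial_\lambda v^*|\lesssim\frac{\min\{m_i,\mu\}}{\sqrt{m_i\mu}}\le1 .
\end{equation}
A straight side of weight $M$ is no longer than the arc which its beads occupied after the first move. It thus has length $\lesssim M$, and each bead on it has length $\lesssim m_i$. When a triangle $PQR$ is removed, with weights $M_1$ on $PQ$ and $M_2\le M_1$ on $QR$, the displacement is largest at $Q$. There it is at most
\[
|Q-R|+|P-R|\,M_2/(M_1+M_2)\lesssim M_2 .
\]
So~\eqref{eq:bilinear} covers the triangles, the last move, and the straight beads at rest.

For a curved bead at rest or in the first move, let $x(t)$ be its coordinate on its axis. Then $|\nabla^2v^*|\lesssim1+|p_i''(x)||x'|^2$ and $|x'|\lesssim w_i/\sqrt{m_i^0}$. These terms are bounded in $L^q$ by Lemma~\ref{lem:comp} and~\eqref{eq:curv}.

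For a corridor $K$, write $v^*=G(X)$. The end on which the move starts carries a bead adjacent to a side, so its weight is at least $m_K\ge w$. Hence every bead involved has length at most $\min\{m_i,w\}$ in the chart, and it is displaced by at most $2w$. As in~\eqref{eq:bilinear}, we get $|\nabla^2X|\lesssim1$, and also $|\nabla X|^2\lesssim w$. Moreover $|\nabla X_1|\lesssim w/\sqrt{m_K}$, because $X_1$ depends on $t$ only along the two sides. Consequently
\[
|\nabla^2v^*|\lesssim1+\big(|(p^-)''|+|(p^+)''|\big)(X_1)\,|\nabla X_1|^2 .
\]
Lemma~\ref{lem:comp} and~\eqref{eq:curv} again bound the total contribution.

\medskip
{\bf Tameness:} In the moves (1) and (2), each moving arc has fixed endpoints. Its other points travel along disjoint segments, through the region under a tent or through the interior of a convex cell (in the chart, for a corridor). Thus each point of $\overline D$ other than the barycenter of the root is reached by exactly one value of $t$, during a closed interval of $\lambda$, possibly a single instant.

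The Jacobian with respect to $(\xi,\zeta)$ is positive on a moving arc, except at its fixed endpoints. This is clear for tents. For a move from $c_0(\xi)$ to $c_1(\xi)$ in a convex cell, the Jacobian is
\[
(1-\zeta)\det(c_0',c_1-c_0)+\zeta\det(c_1',c_1-c_0),
\]
and both determinants are positive. In the last move, the Jacobian is positive for $\zeta<1$. Also $\partial_\xi v^*\ne0$ at all times but the last.

Let $Y$ consist of the positions of the ends of beads before and after the moves. Then (T1) holds. To check (T2), note that by~\eqref{eq:S},
\[
|\nabla v^*|^2\le C_*\big(\xi(1-\xi)|\partial_\xi v^*|^2+\zeta(1-\zeta)|\partial_\zeta v^*|^2\big).
\]
If the end $\xi=0$ rests at $y$, then $|\partial_\zeta v^*|\le C_*\xi$ and $\xi\le C_*|v^*-y|$ nearby. If it leaves $y$ at $\zeta=0$, then the Jacobian is positive there, so $\xi+\zeta\le C_*|v^*-y|$. The other corners of a rectangle are analogous. At the barycenter $y$, both $|\nabla v^*|^2\le C_*(1-\zeta)$ and $1-\zeta\le C_*|v^*-y|$ hold.
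\end{proof}

It remains to connect $c^*$ to a prescribed parametrization.

\begin{theorem}\label{thm:ext}
Let $a_1,\dots,a_n$ be a positively oriented closed chain bounding $D$. Let $c:\R/\mathbb Z\to\partial D$ be a $C^1$ map which equals $a_k\circ\sigma_k$ on consecutive intervals $I_k$, after each $I_k$ is identified affinely with $[0,1]$. Assume that $\sigma_k$ is a bijection of $[0,1]$ with $\sigma_k'>0$ in $(0,1)$ and $|\sigma_k''|\lesssim1$. Then there is a tame map $v:\overline\DD\to\overline D$ with $v(\rho e^{2\pi it})=c(t)$ for $\rho\ge3/4$ and
\[
\|\nabla v\|^q_{W^{1,q}(\DD)}\lesssim N^q:=\sum_k\tau_k^{2q}|I_k|^{1-2q}.
\]
Moreover $Y\cap\partial D=c(\{c'=0\})$, and the fiber over any other point of $\partial D$ is an arc which meets $\partial\DD$ at one of its ends only.
\end{theorem}
\begin{proof}
By H\"older's inequality, $\sum\tau_k\le N^{1/2}$. We may thus scale so that $\sum\tau_k=1\le N$. By~\eqref{eq:weights}, we may also rescale the period of $c^*$ to $1$. Then $c^*=a_k\circ\sigma_k^*$ on intervals $I_k^*$ with $|I_k^*|\gtrsim\tau_k$. In the variable $t$, the definition of the weights gives
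\begin{equation}\label{eq:star}
|(\sigma_k^*)'|\lesssim\tau_k^{-1},\qquad |a_k'||(\sigma^*_k)''|\lesssim1+|a_k''(\sigma_k^*)|\,|(\sigma_k^*)'|^2 .
\end{equation}
We join $c$ to $c^*$ by parametrizations $u(\cdot,\lambda)=a_k\circ\sigma(\cdot,\lambda)$, $0\le\lambda\le3$, in three stages. Each is linear in $\zeta=S(\lambda-j)$, where $j=0,1,2$.

First, interpolate on $I_k$ from $\sigma_k$ to $S$. Here $|\nabla\sigma|^2+|\nabla^2\sigma|\lesssim|I_k|^{-2}$, so $\int|\nabla^2u|^q\lesssim N^q$ by Lemma~\ref{lem:comp}. Second, move the endpoints of $I_k$ to those of $I_k^*$, rescaling $a_k\circ S$ affinely. If $L_k$ is the current length of the interval, then for each $\lambda$
\[
\int|\nabla^2u|^q\,dt\lesssim\sum\tau_k^{2q}L_k^{1-2q}\lesssim N^q+1 .
\]
Third, interpolate on $I_k^*$ from $S$ to $\sigma_k^*$. By~\eqref{eq:star} and Lemma~\ref{lem:comp}, this contributes $\lesssim\sum(|I_k^*|+\tau_k)\lesssim1$. The map $u$ is $C^1$: at a node, its one-sided derivatives in $t$ both equal $(1-\zeta)c'$ in the first stage, and vanish afterwards.

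At a node where $c'=0$, condition (T2) holds for $u$. Indeed, taking the node to be $\sigma=0$, each of $\sigma_k,S,\sigma_k^*$ satisfies $(\sigma')^2\le C_*\sigma$. By convexity and~\eqref{eq:S}, we then have $|\nabla\sigma|^2\le C_*\sigma$ in all three stages.

Near every other end $y$ of a bead, $\partial D$ is a $C^1$ curve, and we push it inwards. Let $\Theta_s$ be the flow of $\sum_y\psi_y\nu_y$, where $\nu_y$ is the inner normal at $y$. The smooth functions $\psi_y\ge0$ satisfy $\psi_y(y)=1$, and are supported in small disjoint discs which contain no other end of a bead and in which $\partial D$ is a graph transversal to $\nu_y$. Define
\[
v=\Theta_{\eps S(\lambda/3)}(u)\quad(0\le\lambda\le3),\qquad v=\Theta_\eps\big(v^*(t,\lambda-3)\big)\quad(\lambda\ge3).
\]
For small $\eps>0$, the bound on the second derivatives persists. The moving points of $\partial D$ sweep out the region between $\partial D$ and $\Theta_\eps(\partial D)$ once, transversally and with positive orientation. The fibers of $u$ are graphs over $\lambda$. Hence $\det\nabla v\ge0$, and (T1) holds outside the image under $\Theta_\eps$ of the set $Y$ of Lemma~\ref{lem:scheme}.

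Condition (T2) has to be checked only at a pushed end $y=a_k(\sigma_0)$, as $\lambda\uparrow3$. There
\[
|\nabla v|^2\le C_*\big(1-\zeta+|\sigma_k^*-\sigma_0|\big)\le C_*\big(1-\zeta+|\sigma-\sigma_0|\big)\le C_*|v-\Theta_\eps(y)|,
\]
where the last step uses transversality. Finally, identify the cylinder with the annulus $1/2\le\rho\le3/4$, with $\lambda$ increasing inwards. Extend $v$ by $c$ outside and by a constant inside.
\end{proof}

\section{Approximation of homeomorphisms}\label{sec:main}
Let $f:\Omega\to\Omega'$ be an orientation-preserving homeomorphism in $W^{2,q}_{\rm loc}$. We first regularize $f$ where it is close to a nonconstant affine map. The next lemma is needed because $\nabla f$ may be discontinuous when $q\le2$. The matrix $A$ in it may be singular.

\begin{lemma}\label{lem:whitney}
Let $\eta>0$ be a sufficiently small constant. Let $U\Subset\Omega$ be a domain, and let $A\ne0$ be a matrix with
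\begin{equation}\label{eq:good}
\fint_{B(x,\rho)}\big(|\nabla f-A|+\rho|\nabla^2f|\big)\le\eta|A|
\end{equation}
for all $x\in\partial U$ and $\rho\le2\diam U$, these balls being contained in $\Omega$. Put $\delta=\dist(\cdot,\partial U)$ and $B^x=B(x,\delta(x)/2)$. Then there is an orientation-preserving $C^1$ diffeomorphism $v:U\to f(U)$ with
\begin{equation}\label{eq:whitney}
\sum_{k=0}^2\|\delta^{k-2}\nabla^k(v-f)\|_{L^q(U)}\lesssim\|\nabla^2f\|_{L^q(U)},\qquad
\Big|\nabla v(x)-\fint_{B^x}\nabla f\Big|\lesssim\beta(x):=\delta(x)\fint_{B^x}|\nabla^2f| .
\end{equation}
\end{lemma}
\begin{proof}
After rotations and scaling, $A=\operatorname{diag}(1,a)$ with $|a|\le1$. Let $P_x$ be the affine map for which $f-P_x$ and its gradient have mean zero on $B^x$. By~\eqref{eq:good} and the embedding $W^{2,1}\subset C^0$, we have $\beta+|\nabla P_x-A|\lesssim\eta$ and $|f-P_x|\lesssim\beta\delta$ on $B^x$.

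Fix a small absolute constant $\theta$, before choosing $\eta$, and a regularized distance $\hat\delta\approx\theta\delta$ with $|\nabla^k\hat\delta|\lesssim\theta\delta^{1-k}$ for $k\le2$. Let $F$ be the mollification of the first component of $f$ at scale $\hat\delta$, with an even kernel. On $B(x,\delta/4)$, it differs from the first component of $P_x$ by a function whose derivatives of order $k\le2$ are $\lesssim\beta\delta^{1-k}$. In particular, $(s,t)=(F,x_2)$ are coordinates on this ball, and the level curves of $F$ are nearly vertical.

Cover $U$ with bounded overlap by balls $B(z_j,\delta_j)$, where $\delta_j=\theta\delta(z_j)$. By Fubini's theorem, choose horizontal segments $L_j$ of length $\delta(z_j)/4$, centered in these balls and at distinct heights $t_j$, with the following properties. The restriction of $f$ to $L_j$ is in $W^{2,q}$, and the means over $L_j$ of $|\nabla^2f|$, of $|\nabla^2f|^q$ and of $|\nabla f-\fint_{B}\nabla f|$ are $\lesssim$ their means over $B=B(z_j,\delta(z_j)/4)$. Then $f(L_j)$ is the graph of a function $G_j\in W^{2,q}$.

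Consider the indices with $|z_j-x|\le100\,\theta\delta(x)$. Write the second component of $P_x$ as $l(P_x^{(1)},x_2)$, where $l$ is affine with bounded gradient. Then
\begin{equation}\label{eq:Gj}
\delta^{-1}|G_j-l(\cdot,t_j)|+|G_j'-\partial_sl|\lesssim\beta(x),\qquad \fint|G_j''|^q\lesssim\fint_{B^x}|\nabla^2f|^q .
\end{equation}
For two such indices, $t_i<t_j$ implies $G_i(s)<G_j(s)$ when $|s-F(x)|\le\delta/32$. To see this, let $R$ be the rectangle between $L_i$ and $L_j$ of width $\delta/8$, centered horizontally at $x$. The images of its vertical sides lie to the left and to the right of that strip, and the two graphs are disjoint. The opposite order would thus give $f(\partial R)$ winding number $-1$ around the points between the graphs. The same argument shows that these points belong to $f(R)$.

We now interpolate between the graphs while keeping their order. Let $0\le b_j(s)\le1$ be a standard cutoff which equals $1$ for $|s-F(z_j)|\le2\delta_j$ and vanishes for $|s-F(z_j)|\ge3\delta_j$. On each level curve $\{F=s\}$, mark its crossing with $L_j$ with probability $b_j(s)$, independently in $j$. Every point has crossings marked with probability one both above and below it, within distance $10\,\theta\delta$. Interpolate the values $G_j(s)$ linearly in $t$ between consecutive marked crossings. Take the expectation, and then mollify along the level curve at scale $\hat\delta$ in $t$, with an even kernel. The result has the form $\sum\chi_jG_j(F)$, where locally only boundedly many indices occur, all of the kind considered above, and
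\[
\chi_j\ge0,\qquad\sum\chi_j=1,\qquad\sum\chi_jt_j=x_2,\qquad|\nabla^k\chi_j|\lesssim\delta^{-k}\quad(k\le2).
\]
For the last bound, derivatives in $s$ fall on the $b_j$ and those in $t$ on the kernel. Each linear interpolant has positive slope, and $|\nabla\hat\delta|$ is small, so the result has positive derivative along the level curves. Therefore $v=(F,\sum\chi_jG_j(F))$ is $C^1$, has positive Jacobian, and takes its values in $f(U)$. Its second component is
\[
l(F,x_2)+\sum\chi_j\,\big(G_j(F)-l(F,t_j)\big),
\]
so~\eqref{eq:Gj} and Poincar\'e's inequality give~\eqref{eq:whitney}. Finally $|v-f|\lesssim\eta\delta$. Thus $v$ has the boundary values of $f$, and is a proper map of degree one onto $f(U)$.
\end{proof}

\begin{lemma}\label{lem:reduce}
For every $\eps>0$ there are a gauge $r$, a relatively closed set $Z\subset\Omega$, and an orientation-preserving homeomorphism $g:\Omega\to\Omega'$ which is a smooth diffeomorphism on $\Omega\setminus Z$, such that
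\[
\|g-f\|_r^q+\int_{Z^*}\big(|\nabla^2g|^q+r^{-q}|\nabla g|^q\big)\lesssim\eps,\qquad Z^*=\bigcup_{x\in Z}B(x,r(x)/2).
\]
\end{lemma}
\begin{proof}
Fix a small $\eta$. Given a gauge, put $B_x=B(x,r(x))$, $A_x=\fint_{B_x}\nabla f$, and
\[
Z=\Big\{x:\ r(x)\fint_{B_x}|\nabla^2f|\ge\eta^2|A_x|\Big\}.
\]
For $x\notin Z$, let $E_x$ be the open set of points of $\frac12B_x$ at which~\eqref{eq:good}, with $A=A_x$, fails for some $\rho\le r(x)/4$. Lemma~\ref{lem:content}, applied to a cutoff of $\nabla f-A_x$, gives $\mathcal H^1_\infty(E_x)\le C\eta\,r(x)$ with an absolute constant $C$.

A common Lebesgue point of $\nabla f$ and $\nabla^2f$ at which $\nabla f\ne0$ belongs to no $E_x$, and to no $B_x$ with $x\in Z$, once the gauge is small enough at that point. Also $\nabla^2f=0$ almost everywhere on $\{\nabla f=0\}$. Exhausting $\Omega$ by compact sets, we can therefore choose $r$ so that the integral of $|\nabla^2f|^q$ over the union of all these sets is less than $\eps$. For $x\in Z$, Poincar\'e's inequality gives $\int_{B_x}r^{-q}|\nabla f|^q\lesssim\int_{B_x}|\nabla^2f|^q$. A Vitali covering then yields
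\begin{equation}\label{eq:small}
\int_{Z^*}\big(|\nabla^2f|^q+r^{-q}|\nabla f|^q\big)\lesssim\eps .
\end{equation}

Choose a locally finite set of points $x_j\notin Z$ such that the balls $\frac18B_{x_j}$ cover $\Omega\setminus Z$ and the balls $\frac1{20}B_{x_j}$ are disjoint. Let $E=E'\cup\bigcup E_{x_j}$, where $E'$ is the set from the second part of Lemma~\ref{lem:content}. We can arrange that $\int_E|\nabla^2f|^q<2\eps$ and $\mathcal H^1_\infty(E\cap B_{x_j})\le C\eta\,r(x_j)$. A component $U$ of $E$ which meets $\frac18B_{x_j}$ has diameter at most $C\eta\,r(x_j)$. Its boundary lies in $\frac12B_{x_j}\setminus E_{x_j}$, so Lemma~\ref{lem:whitney} applies to it.

Make this replacement in every component of $E$ which meets $\Omega\setminus Z$. By~\eqref{eq:whitney}, the resulting bijection $\tilde f:\Omega\to\Omega'$ satisfies $\|\tilde f-f\|_r^q\lesssim\eps$. It is continuous, and hence a homeomorphism. We claim that it is $C^1$ on $\Omega\setminus Z$. Let $x\notin Z\cup E$, and let $x'\to x$ with $x'\in E$. A nearest point $x''\notin E$ to $x'$ also tends to $x$, and by~\eqref{eq:whitney} and~\eqref{eq:uniform},
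\[
|\nabla\tilde f(x')-\nabla f(x'')|\lesssim\fint_{B(x'',\rho)}\big(|\nabla f-\nabla f(x'')|+\rho|\nabla^2f|\big)\to0,\qquad\rho=2|x'-x''| .
\]
Since $\nabla f$ is continuous on $\Omega\setminus E$ and agrees there with $\nabla\tilde f$ almost everywhere, the claim follows. By~\eqref{eq:good} and Lemma~\ref{lem:whitney}, $\nabla\tilde f\ne0$ outside $Z$. Now apply Lemma~\ref{lem:rank} with $O=\tilde f(\Omega\setminus Z)$, and use~\eqref{eq:small}.
\end{proof}

Near $Z$ we will keep only the images of the edges of a triangulation. These have to be turned into chains.

\begin{lemma}\label{lem:arcs}
Let $\gamma\in W^{2,q}((0,1);\R^2)$ be injective on $[0,1]$, and let $\kappa=\|\gamma'\|_{L^\infty}+\|\gamma''\|_{L^q}$.
\begin{enumerate}
\item If $\gamma'$ has no zero, then $[0,1]$ can be divided into intervals $I_k$ on which $\gamma$ rescales to pieces $a_k$ with $\sum\tau(a_k)^{2q}|I_k|^{1-2q}\lesssim\kappa^q$.
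\item If $\gamma'(0)$ and $\gamma'(1)$ are nonzero, then for all small $\rho>0$ there is a chain of cost $\lesssim\sqrt\kappa$ from $\gamma(0)$ to $\gamma(1)$ which follows $\gamma$ near its ends. It consists of subarcs of $\gamma$ and of segments within distance $\rho$ of $\gamma(\{\gamma'=0\})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $\int_0^1|\gamma''|/|\gamma'|\le1$, use one interval. Otherwise use intervals on which this integral lies in $[\frac12,1]$. On each of them $|\gamma'|\lesssim\int_{I_k}|\gamma''|$, and hence $\tau(a_k)^{2q}|I_k|^{1-2q}\lesssim\int_{I_k}|\gamma''|^q$.

(2) Put $\omega(I)=|I|^{1-1/(2q)}\|\gamma''\|_{L^q(I)}^{1/2}$. By H\"older's inequality, the sum of $\omega$ over nonoverlapping intervals is at most $\sqrt\kappa$. If $I$ contains a zero of $\gamma'$, then $|I|\max_I|\gamma'|\le\omega(I)^2$. In that case (1) shows that the restriction of $\gamma$ to any closed subinterval of $I$ without zeros is a chain of cost $\lesssim\omega(I)$.

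Let $b_0=0$. Given $b_{j-1}$, let $z_j$ be the first zero of $\gamma'$ in $[b_{j-1},1]$. Let $s_j$ and $b_j$ be the first and last times in $[b_{j-1},1]$ at which $\gamma$ lies in $\Delta_j=\overline B(\gamma(z_j),\rho)$. For small $\rho$, these discs contain neither endpoint of $\gamma$. Since $b_j-z_j\ge\rho/\kappa$, the process stops, leaving a last arc without zeros, of cost $\lesssim\sqrt\kappa$. Any subarc of $\gamma([b_{j-1},s_j])$ costs $\lesssim\omega([b_{j-1},z_j])$. Any segment in $\Delta_j$ costs $\lesssim\sqrt\rho\le\omega([z_j,b_j])$.

Among these discs and nondegenerate arcs, take a shortest sequence from the first arc to the last in which consecutive members meet. Nonconsecutive members are disjoint, and so are any two of the arcs. From each arc keep a minimal subarc which joins its neighbors, or its neighbor and the endpoint of $\gamma$. Choose a common point in any two consecutive discs, and cross each disc by a segment. The resulting path is simple and has cost $\lesssim\sqrt\kappa$. It has no cusps: a subarc meets an adjacent disc only at its endpoint, and two consecutive segments cannot overlap.
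\end{proof}

\begin{theorem}\label{thm:main}
Let $1\le q<\infty$, let $\Omega,\Omega'\subset\R^2$ be open, and let $f:\Omega\to\Omega'$ be a homeomorphism in $W^{2,q}_{\rm loc}$. For every $\eps>0$ there is a smooth diffeomorphism $f_\eps$ of $\Omega$ onto $\Omega'$ with
\[
f_\eps-f\in W_0^{2,q}(\Omega;\R^2),\qquad\|f_\eps-f\|_{W^{2,q}(\Omega)}+\|f_\eps-f\|_{L^\infty(\Omega)}<\eps .
\]
The same holds with a $C^1$ diffeomorphism which is piecewise quadratic on a locally finite triangulation of $\Omega$.
\end{theorem}
\begin{proof}
Treating the components separately and reflecting if necessary, we may assume that $\Omega$ is connected and that $f$ preserves orientation. Take $r,Z,g$ from Lemma~\ref{lem:reduce}, and put $e=|\nabla^2g|^q+r^{-q}|\nabla g|^q$. We construct a tame map $v:\Omega\to\Omega'$ with $\|v-g\|_r^q\lesssim\eps$. Since $\eps$ is arbitrary, Lemma~\ref{lem:trunc} then gives the first assertion.

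\medskip
{\bf The triangulation:} Take a triangulation associated with $r$, and let $\theta$ be a small absolute constant. Move each vertex $z$ independently and uniformly at random in a disc of radius $\theta r_z$, where $r_z$ is the gauge at its original position. The result is still a triangulation with angles $\gtrsim1$. Call a triangle \emph{bad} if it meets $Z$ for some position of the vertices, and call its edges and vertices \emph{marked}. These notions are not random, and $g$ is a smooth diffeomorphism near every triangle which is not bad.

Next we flatten the marked edges and vertices. Let $b$ be smooth and odd, with $b'(0)=0$, $b'>0$ elsewhere, and $b(s)=s$ for $|s|\ge1/2$. After a similarity, a marked edge is $[0,1]\times\{0\}$. In the lens $|s|<d(t):=\theta t(1-t)$, set $\phi_E(t,s)=(t,d(t)\,b(s/d(t)))$. In the disc of radius $\theta r_z$ about a marked vertex $z$, let $\phi_V$ be a radial homeomorphism of fixed profile. We take it to be a diffeomorphism away from $z$, the identity near the boundary of the disc, and equal to $z+|x-z|(x-z)/r_z$ near $z$. Both maps are the identity elsewhere.

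The second derivatives of $\phi_E$ are bounded by a constant over the distance to the ends of the edge. So $\phi=\phi_E\circ\phi_V$ is a $C^{1,1}$ homeomorphism with $|\nabla\phi|+r|\nabla^2\phi|\lesssim1$. It preserves each triangle, and its normal derivative vanishes on the marked edges. Its gradient vanishes only at the marked vertices, near which $|\nabla\phi|^2\le C_*|\phi-z|$.

For a triangle $T$ with a marked vertex, let
\[
\mathcal E_T=\int_T(e+e\circ\phi)\,dx+\int_{\partial T}r\,e\,ds .
\]
The joint density of the three vertices is $\lesssim r^{-6}$, and the definition of $\phi$ on $T$ commutes with translations. Integrating first over translations of a triangle of fixed shape, we find that the expectation of $\mathcal E_T$ is $\lesssim$ the integral of $e$ over a neighborhood of $T$ in $Z^*$. These neighborhoods have bounded overlap. Hence we can fix the vertices so that $\sum\mathcal E_T\lesssim\eps$, and so that $g$ is $W^{2,q}$ on every edge, with derivatives given by restriction. If $\gamma$ is the restriction of $g$ to an edge of $T$, parametrized on $[0,1]$, then
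\begin{equation}\label{eq:edge}
\kappa^q\lesssim r^{2q-2}\mathcal E_T .
\end{equation}

\medskip
{\bf The edges:} Suppose that a marked edge belongs to a triangle which is not bad. We keep its image, divide it into pieces by Lemma~\ref{lem:arcs}(1), and parametrize it by $g\circ\phi$. On the edge, scaled to unit length, every interval satisfies $|I|^2\lesssim|\phi(I)|\lesssim|I|$. Thus this parametrization has the form required in Theorem~\ref{thm:ext}, and contributes $\lesssim\kappa^q$ to $N^q$.

The other marked edges lie between two bad triangles. For each vertex $z\in Z$, choose a small closed disc about $g(z)$. These discs are to be disjoint, and to miss the images of the edges which do not contain $z$. By Sard's theorem, we may assume that their boundaries contain no point $\gamma(s)$ with $\gamma'(s)=0$. Replace the image of each edge at $z$, up to its last exit from the disc, by a radius. Apply Lemma~\ref{lem:arcs}(2) to the remaining part of each edge, with $\rho$ so small that the new segments avoid these discs and all other edges, old or new. We obtain an embedded graph without cusps, whose edges are chains of cost $\lesssim\sqrt\kappa$. Give each piece a parameter interval proportional to its cost, and take $\sigma_k=S$. The contribution of such an edge to $N^q$ is again $\lesssim\kappa^q$.

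We can keep each new edge in an arbitrarily small simply connected neighborhood of the old one. The winding number of the new image of $\partial T$ then agrees with that of $g(\partial T)$ outside these neighborhoods. Hence the new image is positively oriented, and the domains $D_T$ which these curves bound form a locally finite family of relatively compact subsets of $\Omega'$. Each edge occurs twice with opposite orientations, so the sum of all the winding numbers is unchanged. Therefore the $D_T$ are disjoint, and their closures cover $\Omega'$.

\medskip
{\bf The triangles:} If $T$ is not bad, put $v=g\circ\phi$ on $T$. If $T$ is bad, put $v=v_T\circ H$, where $v_T$ is given by Theorem~\ref{thm:ext} and $H:T\to\overline\DD$ is chosen as follows. With $T$ scaled to unit diameter, $H$ is uniformly bi-Lipschitz and orientation-preserving. It is smooth away from the vertices, with $|\nabla^2H|\lesssim1/\varrho$, where $\varrho$ is the distance to the vertices. It maps each edge with constant speed onto a third of the circle, and normal directions to normal directions. Such a map is obtained by opening each angle to $\pi$ in polar coordinates and extending smoothly.

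The boundary curve $c$ has zero derivative at the vertices. Near them, we thus have $|\nabla v_T|\circ H\lesssim\varrho^{1-1/q}\|c''\|_{L^q}$, where $\|c''\|_{L^q}\lesssim N$. The term of $|\nabla^2v|^q$ involving $\nabla^2H$ is then $\lesssim N^q/\varrho$, which is integrable. Scaling back and using~\eqref{eq:edge}, we get
\[
\int_T\big(|\nabla^2v|^q+r^{-q}|\nabla v|^q\big)\lesssim\mathcal E_T .
\]
By the chain rule, the same bound holds for the other triangles with a marked vertex. On the remaining triangles, $v=g$.

Along a marked edge, the two definitions of $v$ agree and have zero normal derivative. So $v\in C^1\cap W^{2,q}_{\rm loc}$. Since $v=g$ at the vertices, the Sobolev embedding on each triangle gives $\|v-g\|_r^q\lesssim\sum\mathcal E_T\lesssim\eps$.

The map $v$ is a proper surjection onto $\Omega'$ with $\det\nabla v\ge0$. Let $Y$ be the union of the finite sets belonging to the maps $v_T$. On a common edge these sets agree,  by Theorem~\ref{thm:ext}. Over a point of an edge which is not in $Y$, the fiber consists of two arcs joined at an end, or of one arc, or of a point. Thus (T1) and (T2) follow from the corresponding properties of $v_T$ and $\phi$, and $v$ is tame.

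\medskip
{\bf Interpolation:} Let $f_\eps$ be the smooth diffeomorphism which we have obtained. Let $\Pi f_\eps$ be its Powell--Sabin interpolant on a triangulation associated with a gauge $r'$. This map is $C^1$ and piecewise quadratic. For $k\le2$, the error $|\nabla^k(\Pi f_\eps-f_\eps)|$ is $\lesssim(r')^{3-k}$ times the local maximum of $|\nabla^3f_\eps|$; see~\cite[Chapter~6]{LS}. If $r'$ is small enough, then~\eqref{eq:deg} holds and $\|\Pi f_\eps-f_\eps\|_r$ is as small as we like. This proves the second assertion.
\end{proof}

\begin{Remark}
Theorem~\ref{thm:main} supplies injective finite element recovery sequences for every energy which is continuous in the $W^{2,q}$ norm. The Jacobians of our approximations are positive, but we give no lower bound for them. Energies which blow up as $\det\nabla f\to0$ are therefore not covered. Hencl's question is posed in every dimension, and we make no claim about dimensions three and higher.
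\end{Remark}

\appendix
\section{Calculus lemmas}

\begin{lemma}\label{lem:comp}
Let $R$ be a rectangle with sides $\lesssim1$, and let $\sigma$ be a $C^1$ function from $R$ to an interval $J$ with $|\nabla\sigma|\le V$. Suppose that $\sigma$ has at most three intervals of monotonicity on each horizontal and each vertical line. Then for every Borel function $\psi\ge0$,
\[
\int_R\psi(\sigma)|\nabla\sigma|^{2q}\lesssim V^{2q-1}\int_J\psi .
\]
In particular, if $\sigma$ and $a$ are in $W^{2,q}$, then so is $a\circ\sigma$, and the chain rule holds.
\end{lemma}
\begin{proof}
Use $|\nabla\sigma|^{2q}\le V^{2q-1}(|\partial_1\sigma|+|\partial_2\sigma|)$ and change variables on each line. For the last claim, approximate $a$ by smooth functions.
\end{proof}

We write $\mathcal H^1_\infty$ for the one-dimensional Hausdorff content.

\begin{lemma}\label{lem:content}
For $u\in W^{1,1}(\R^2)$ and $s>0$, the set where $\sup_\rho\fint_{B(x,\rho)}(|u|+\rho|\nabla u|)>s$ is open, and its content is at most $C\|\nabla u\|_{L^1}/s$.

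Consequently, for $f\in W^{2,1}_{\rm loc}(\Omega)$ there is an open set $E'$, with content as small as desired in each member of a locally finite family of balls, such that $\nabla f$ has a continuous representative on $\Omega\setminus E'$ and
\begin{equation}\label{eq:uniform}
\fint_{B(x,\rho)}\big(|\nabla f-\nabla f(x)|+\rho|\nabla^2f|\big)\to0\qquad\text{as }\rho\to0,
\end{equation}
locally uniformly for $x\in\Omega\setminus E'$.
\end{lemma}
\begin{proof}
For the means of $|u|$, this is the inequality $\mathcal H^1_\infty(\{Mu>s\})\le C\|\nabla u\|_{L^1}/s$ for the Hardy--Littlewood maximal function; see Adams~\cite{Adams}. For the means of $\rho|\nabla u|$, it follows from the Vitali covering lemma. For the second part, choose smooth $f_k$ which converge to $f$ sufficiently fast in $W^{2,1}$ on each member of a locally finite cover. Apply the first part to cutoffs of $\nabla(f-f_k)$ with $s=2^{-k}$, and let $E'$ be the union of the exceptional sets. Outside $E'$, the gradients $\nabla f_k$ converge uniformly, and~\eqref{eq:uniform} follows from the same statement for each $f_k$.
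\end{proof}

\end{document}
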